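\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=0.9in]{geometry}
\usepackage{hyperref}

\newcommand{\Pb}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Id}{\mathbf{1}}
\newcommand{\e}{\varepsilon}
\newcommand{\A}{\mathcal{A}_{\rm stat}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\sv}{\mathsf{v}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\so}{\mathsf{1}}
\newcommand{\sz}{\mathsf{0}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}

\title{The long-time tails of the stationary ASEP}
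\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider time correlations of spatially summed observables in the stationary asymmetric simple exclusion process on $\Z$. For any two local observables, any density and any non-zero asymmetry, we prove the $t^{-2/3}$ long-time tail pointwise in time and compute its amplitude. For the current this gives the tail and the $\omega^{-1/3}$ excess noise predicted by van Beijeren, Kutner and Spohn in 1985. At finite times we show that the Green--Kubo integrand is a multiple of a survival probability, so it is positive and decreasing. For pair observables of range $t^{2/3}$ we obtain a crossover function from the two-point law of the Airy$_{\rm stat}$ process.
\end{abstract}

\tableofcontents

\section{Introduction}

\paragraph{Background.} In a system with a conserved density, the time correlation of a spatially summed observable is expected to relax like a power of time. Such long-time tails were first observed in fluids by Alder--Wainwright~\cite{AW70}. For driven lattice gases in one dimension, van Beijeren--Kutner--Spohn~\cite{BKS85} predicted that the total current correlation decays like $t^{-2/3}$, and hence that the current noise diverges like $\omega^{-1/3}$ at low frequency. The same tail is expected for any local observable, with an amplitude proportional to the second derivative of its mean as a function of the density. See~\cite{vB12,Spo14} for the present form of the theory.

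The standard test case is the asymmetric simple exclusion process (ASEP). By the Green--Kubo formula, the total current correlation is a multiple of the second time derivative of the variance of a second class particle. This variance is well understood. Superdiffusivity was proved, in the sense of Laplace transforms, by Landim--Quastel--Salmhofer--Yau~\cite{LQSY04} and Quastel--Valk\'o~\cite{QV07}. Bal\'azs--Sepp\"al\"ainen~\cite{BS10} obtained the order $t^{4/3}$. The constant follows from convergence to the scaling function of Pr\"ahofer--Spohn~\cite{PS04}, see~\cite{FS06,BFP14} for the totally asymmetric process (TASEP) and~\cite{Agg18,LS23} in general.

These results control the correlation only after two integrations in time. The dynamics is not reversible, so the spectral theorem gives no monotonicity with which to undo the integrations. To our knowledge, neither the sign of the correlation nor its pointwise order of decay had been established.

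\paragraph{Main contribution.} We prove the long-time tail of ASEP pointwise in time, with its exact amplitude, for \emph{every} pair of local observables (Theorem~\ref{thm:asymptotic}). The excess noise follows (Corollary~\ref{cor:noise}).

Both rest on a finite-time result (Theorem~\ref{thm:finite}). It identifies the Green--Kubo integrand with the probability that two neighboring second class particles have not yet collided. It also bounds the time derivative of any total correlation by collision probabilities. Finally we describe the crossover that occurs when the range of one observable is comparable to the correlation length $t^{2/3}$ (Theorem~\ref{thm:crossover}).

Our argument bears some resemblance to the treatment of stationary last passage percolation by Betea--Ferrari--Occelli~\cite{BFO22}, which goes back to~\cite{BR00,FS06,BFP10}. There one adds a random weight at the corner, recovers the stationary multipoint law by a first order operator (the shift argument), and continues a parameter to a value where the added weight is no longer a random variable. For TASEP on $\Z$, the corner of the stationary model corresponds to a hole--particle pair inserted in a Bernoulli configuration. We insert a random pair, equal to $01$ with probability $\lambda$ and to $10$ otherwise, and continue $\lambda$ to $p/(p-q)$, where $p>q$ are the jump rates. For $q>0$ this gives a signed measure, and it evolves exactly as a second class particle does. A six-term difference then plays the role of the shift operator. We use the output of the method of~\cite{BFP10,BFO22}: the stationary one-point law fixes our amplitude, and the stationary two-point law fixes the crossover.

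Several ingredients have predecessors. For TASEP, the pair representation of a second class particle is due to Ferrari--Pimentel~\cite{FP05}. Ferrari--Gon\c{c}alves--Martin~\cite{FGM09} related collisions of two second class particles to currents in the rarefaction fan. The reduction of words in Lemma~\ref{lem:words} is in the spirit of the matrix algebra of~\cite{DEHP93}. The estimate in the appendix is of a standard type, see~\cite{SX96,GJ14}.

The geometric analogue of a collision is the coalescence of two geodesics, see Pimentel~\cite{Pim16}. In the directed landscape, Gu--Quastel--Xian~\cite{GQX26} and Zhang~\cite{Zha26} recently expressed coalescence probabilities through height covariances, and Zhang determined the law of the coalescence time at stationarity. We expect our crossover function to be another expression for that law, but we neither prove nor use this.

\paragraph{Motivation.} Pointwise decay is what simulations measure. Some regularity in time is also needed to define the noise spectrum at a real frequency, and estimates on Laplace transforms do not provide it. A second reason is the amplitude. The usual heuristic derivation factorizes a four-point function as if the density field were Gaussian, which it is not on this scale. Our result confirms the predicted dependence on the observables and shows that the factorization gives a different constant (Remark~\ref{rem:constant}).

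\paragraph{Outline.} Section~\ref{sec:results} defines the model, lists the known results that we need, and states our three theorems. They are proved in Sections~\ref{sec:finite}, \ref{sec:asymptotic} and~\ref{sec:crossover} respectively. Appendix~\ref{app} contains a variance bound for time integrals.

\paragraph{Notations.} We fix $p\in(1/2,1]$ and $\rho\in(0,1)$, and set
\begin{equation}
\begin{gathered}
q=1-p,\qquad \gamma=p-q,\qquad \chi=\rho(1-\rho),\qquad c=\gamma(1-2\rho),\\
\ell_t=2\chi^{1/3}(\gamma t)^{2/3},\qquad \sigma_t=\chi^{2/3}(\gamma t)^{1/3}.
\end{gathered}
\end{equation}
The Bernoulli product measure of density $\varrho$ on $\{0,1\}^\Z$ is $\nu_\varrho$. We write $\nu=\nu_\rho$ and $\bar\eta_x=\eta_x-\rho$.

A function is \emph{local} if it depends on finitely many sites. For local $f$, the translate by $x$ is $\tau_xf$, and $\tilde f(\varrho)=\int f\,d\nu_\varrho$. The symbols $\tilde f'$ and $\tilde f''$ denote derivatives at $\varrho=\rho$. We write $f\equiv g$ if $f-g$ is a finite sum of terms $h-\tau_xh$ with $h$ local. The letter $K$ denotes finite constants that may depend on $p$, $\rho$ and the fixed local functions involved, but not on time.

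\section{Model and main results}\label{sec:results}

\subsection{The stationary exclusion process}

\paragraph{Dynamics.} We use the ordered alphabet $0<*<1$, whose letters stand for a hole, a second class particle (a \emph{star}) and a particle. Each bond $(x,x+1)$ carries an independent Poisson clock of rate one. At a ring, the two letters on the bond are put in increasing order with probability $p$, and in decreasing order with probability $q$. All initial conditions are run with the same clocks and the same choices. On $\{0,1\}^\Z$ this is ASEP with jump rates $p$ to the right and $q$ to the left.

We denote the generator by $L$ and the semigroup by $P_t$. Every $\nu_\varrho$ is invariant, and the adjoint $L^*$ is obtained by exchanging $p$ and $q$. The probability that information travels a distance $d$ in a bounded time decays faster than exponentially in $d$. This justifies the sums over $\Z$ below and their termwise differentiation in time.

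\paragraph{Total correlations.} Let $\eta(t)$ be ASEP started from $\nu$. For local $f$ and $g$ define
\begin{equation}
C_{f,g}(t)=\sum_{x\in\Z}\Cov\big(\tau_xf(\eta(t)),\,g(\eta(0))\big).
\end{equation}
This depends on $f$ and $g$ only up to $\equiv$, and
\begin{equation}\label{eq:derivative}
C'_{f,g}=C_{Lf,g}=C_{f,L^*g}.
\end{equation}
Since $L\eta_0\equiv L^*\eta_0\equiv0$, we have for all $t\ge0$
\begin{equation}\label{eq:conservation}
C_{\bar\eta_0,g}(t)=\chi\tilde g',\qquad C_{f,\bar\eta_0}(t)=\chi\tilde f'.
\end{equation}
A special role is played by the pair observables
\begin{equation}
g_r=\sum_{s=1}^r\bar\eta_0\bar\eta_s,\qquad w=g_1=\bar\eta_0\bar\eta_1.
\end{equation}
The current $j=p\eta_0(1-\eta_1)-q\eta_1(1-\eta_0)$ equals $-\gamma w$ plus an affine function. Hence $C_{j,j}=\chi c^2+\gamma^2C_{w,w}$.

\paragraph{Heights and second class particles.} Let $J_x(t)$ be the net number of jumps from $x$ to $x+1$ up to time $t$. The height function is $N(x,t)=N(x,0)+J_x(t)$, where $N(0,0)=0$ and $N(x-1,0)-N(x,0)=\eta_x(0)$. We write $\bar N=N-\E N$.

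Start with one star at the origin and with $\nu$ on the other sites. We denote the position of the star at time $t$ by $Q_t$. If there are two stars, we denote their positions by $X_t<Y_t$. Their \emph{collision time} $T$ is the first time at which a bond carrying both of them rings. We write $T_r$ for the collision time when the stars start at $0$ and $r$, with $\nu$ on the other sites.

\paragraph{Known results.} Let $\A$ be the Airy$_{\rm stat}$ process of~\cite{BFP10}, normalized as in~\cite[Section~2.4]{BFO22}. It is centered, and $\A(y)-\A(x)$ has variance $2|y-x|$. We use the following facts.

\begin{thm}\label{thm:known}
\begin{enumerate}
\item[(a)] \textup{\cite{BS10}} We have $\E Q_t=ct$ and $\Var N(x,t)=\chi\,\E|Q_t-x|$. For each $1\le m<3$, $\E|Q_t-ct|^m\le K\ell_t^m$ for all $t\ge1$.
\item[(b)] \textup{(Green--Kubo formula, \cite{LQSY04,QV07})} We have
\[
\Var Q_t=t+2\gamma^2\chi^{-1}\int_0^t(t-s)\,C_{w,w}(s)\,ds.
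\]
\item[(c)] \textup{(\cite{BFP14} for $q=0$; \cite{Agg18,LS23})} As $t\to\infty$, $(Q_t-ct)/\ell_t$ converges in distribution to the law with density $f_{\rm KPZ}(x)=\frac14\partial_x^2\Var\A(x)$.
\item[(d)] \textup{(\cite{BFP10} for $q=0$; \cite{ACH24})} As $t\to\infty$, the process $x\mapsto-\bar N(\lfloor ct+x\ell_t\rfloor,t)/\sigma_t$ converges to $\A$ in finite-dimensional distributions.
\end{enumerate}
\end{thm}

Parts (b) and (c) are usually stated for the two-point function $\Cov(\eta_x(t),\eta_0(0))=\chi\Pb(Q_t=x)$. In~\cite{ACH24} the limit in (d) appears as the KPZ fixed point with Brownian initial data. We set
\begin{equation}
\mathsf M=\int_\R x^2f_{\rm KPZ}(x)\,dx .
\end{equation}
Numerically $\mathsf M\approx0.5105$, see~\cite{PS04}.

\subsection{Finite-time correlations}

Our first result holds at all times and does not use Theorem~\ref{thm:known}.

\begin{thm}\label{thm:finite}
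Let $f$ be a local function.
\begin{enumerate}
\item[(i)] For all $r\ge1$ and $t\ge0$,
\begin{equation}\label{eq:identity}
C_{w,g_r}(t)=\chi^2\,\Pb(T_r>t).
\end{equation}
\item[(ii)] There is a $K$ such that $|C'_{f,g_r}(t)|\le K\,\Pb(t<T_r\le t+1)$ for all $r\ge1$ and $t\ge0$.
\item[(iii)] Let $h$ be local with $\tilde h(\varrho)=0$ for all $\varrho$. There is a $K$ such that for all $t\ge0$,
\begin{equation}\label{eq:bound}
|C_{f,h}(t)|\le K\sum_{1\le r\le K}\Pb(t<T_r\le t+1).
\end{equation}
In particular, $|C'_{f,g}(t)|$ obeys a bound of this form for every local $g$.
\end{enumerate}
\end{thm}

\begin{rem}
Taking $r=1$ shows that the Green--Kubo integrand $C_{w,w}$ is positive and decreasing. By Theorem~\ref{thm:known}(b), the variance of a second class particle is a convex function of time, with
\[
\frac{d^2}{dt^2}\Var Q_t=2\gamma^2\chi\,\Pb(T_1>t).
\]
Part (iii) shows that $C_{f,h}$ is absolutely integrable in time when $\tilde h$ vanishes identically.
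\end{rem}

\subsection{Asymptotic correlations}

The next theorem is the main result of the paper.

\begin{thm}\label{thm:asymptotic}
For all local functions $f$ and $g$, as $t\to\infty$,
\begin{equation}\label{eq:main}
C_{f,g}(t)=\chi\tilde f'\tilde g'+\frac29\,\mathsf M\,\chi^{5/3}\,\tilde f''\tilde g''\,(\gamma t)^{-2/3}+o(t^{-2/3}).
\end{equation}
Moreover $\int_t^\infty|C'_{f,g}(s)|\,ds=O(t^{-2/3})$. In particular, the total current correlation satisfies
\[
C_{j,j}(t)-\chi c^2\sim\tfrac89\,\mathsf M\,\chi^{5/3}\gamma^{4/3}\,t^{-2/3}.
\]
\end{thm}

\begin{cor}\label{cor:noise}
For local $f$ and $\omega>0$, the noise spectrum
\[
\mathcal S_f(\omega)=2\int_0^\infty\cos(\omega t)\big(C_{f,f}(t)-\chi(\tilde f')^2\big)\,dt
\]
exists as an improper integral, and
\begin{equation}
\lim_{\omega\downarrow0}\omega^{1/3}\mathcal S_f(\omega)=\frac{2\sqrt3}{9}\,\Gamma(\tfrac13)\,\mathsf M\,\chi^{5/3}\gamma^{-2/3}(\tilde f'')^2.
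\end{equation}
\end{cor}

\begin{rem}\label{rem:constant}
The tail in~\eqref{eq:main} equals $\frac49\mathsf M\,\chi^2\tilde f''\tilde g''/\ell_t$. Gaussian factorization with the exact two-point function would replace $\frac49\mathsf M\approx0.227$ by $\frac12\int f_{\rm KPZ}^2\approx0.195$. The numerical values are from~\cite{PS04,Spo14}.
\end{rem}

\subsection{Crossover and the Airy$_{\rm stat}$ process}

For fixed $r$, Theorem~\ref{thm:asymptotic} gives a tail for $C_{f,g_r}$ which is linear in $r$. To describe the regime where $r$ is of order $\ell_t$, define for $x<y$ and $u>0$
\begin{equation}\label{eq:kappa}
\begin{aligned}
\kappa(x,y)&=\tfrac14\,\E\Big[\big(\A(x)+\A(y)\big)\big(\A(y)-\A(x)\big)^2\Big],\\
\Psi(u)&=\int_\R\kappa(x,x+u)\,dx.
\end{aligned}
\end{equation}

\begin{thm}\label{thm:crossover}
The function $\kappa$ is non-negative. The function $\Psi$ is finite and continuously differentiable on $(0,\infty)$, and $\Psi''(u)$ exists for all but countably many $u$. For every such $u$ and every local $f$,
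\begin{equation}
\lim_{t\to\infty}C_{f,\,g_{\lfloor u\ell_t\rfloor}}(t)=\tfrac12\chi^2\tilde f''\,\Big(\Psi'(u)-\tfrac23u\,\Psi''(u)\Big).
\end{equation}
\end{thm}

\begin{rem}
The function $\kappa$ is explicit. The shift argument gives the one-point and two-point distribution functions of $\A$ as $\partial_s\mathcal F_x(s)$ and $(\partial_{s_1}+\partial_{s_2})\mathcal F_{x,y}(s_1,s_2)$. Here $\mathcal F$ is the Fredholm determinant of the extended Airy kernel times the scalar factor given in~\cite{BFP10} and~\cite[Section~2.4]{BFO22}. For $a<b$ one has $(a+b)(b-a)^2=2\iint_{a\le s_1<s_2<b}(s_1+s_2)\,ds_1ds_2$. By Fubini's theorem,
\[
\kappa(x,y)=\frac12\iint_{s_1\ne s_2}(s_1+s_2)\,(\partial_{s_1}+\partial_{s_2})\big(\mathcal F^\wedge-\mathcal F_{x,y}\big)\,ds_1ds_2,
\]
where $\mathcal F^\wedge$ equals $\mathcal F_x(s_1)$ for $s_1<s_2$ and $\mathcal F_y(s_2)$ for $s_2<s_1$.
\end{rem}

\section{Finite-time analysis: proof of Theorem~\ref{thm:finite}}\label{sec:finite}

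\subsection{The extended model and its continuation}

Let $\zeta$ be a configuration with exactly one star, at site $a$. Define $\iota_{01}\zeta\in\{0,1\}^\Z$ as follows: keep the letters to the left of $a$, write $01$ on the sites $a,a+1$, and move the letters that were to the right of $a$ by one step to the right. Define $\iota_{10}\zeta$ in the same way, and put
\begin{equation}
\Lambda_\lambda f(\zeta)=\lambda f(\iota_{01}\zeta)+(1-\lambda)f(\iota_{10}\zeta).
\end{equation}
For $\lambda\in[0,1]$ this replaces the star by a random pair. The value we need lies outside this interval, unless $q=0$.

\begin{lem}\label{lem:pair}
Let $\Lambda=\Lambda_{p/\gamma}$. For every local $f$ and every $\zeta$ with one star,
\begin{equation}
P_t\Lambda f(\zeta)=\Lambda P_tf(\zeta).
\end{equation}
\end{lem}

\begin{proof}
We let the generator act on formal linear combinations of configurations. A bond carrying $ab$ contributes $p(ba-ab)$ if $a>b$, and $q(ba-ab)$ if $a<b$. Write
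\[
\mu=1-\lambda,\qquad v=\lambda\,01+\mu\,10,\qquad s=10-01.
\]
We compare two operations: (I) apply the generator and then substitute $v$ for the star; (II) substitute first and then apply the generator.

Bonds that do not touch the star contribute equally to both. For a bond joining the star to a neighbor, the contributions are:
\[
\begin{array}{c|c|c|c}
\text{letters}&\text{(I)}&\text{(II)}&\text{(I)}-\text{(II)}\\\hline
{*}0&p(0v-v0)&p\lambda(001-010)&-p\mu\;s0\\
{*}1&q(1v-v1)&q\mu(110-101)&q\lambda\;s1\\
0{*}&q(v0-0v)&q\mu(100-010)&q\lambda\;0s\\
1{*}&p(v1-1v)&p\lambda(011-101)&-p\mu\;1s
\end{array}
\]
In (II) there is also the bond inside the pair, which contributes $(q\lambda-p\mu)s$.

At $\lambda=p/\gamma$ we have $q\lambda=-p\mu=pq/\gamma$. So whatever the neighbors of the star are, each of the two adjacent bonds leaves a difference equal to $pq/\gamma$ times the configuration with $s$ in place of the star. The inner bond contributes exactly their sum. Thus $L\Lambda=\Lambda L$.

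On configurations with a fixed finite number of particles both generators are bounded operators, and the claim follows from the exponential series. For general $\zeta$, remove the particles outside $[-n,n]$ and let $n\to\infty$.
\end{proof}

On configurations without a star we set $\Lambda f=f$.

\subsection{From pairs to correlations}

\paragraph{Words.} Let $\mathcal W_n$ be the real span of the words of length $n$ in the letters $\sz,\so$. Words are multiplied by concatenation. We also read a word of length $n$ as the indicator that it occupies the sites $1,\dots,n$. In this way each element of $\bigoplus_n\mathcal W_n$ defines a local function. Set
\begin{equation}
\se=\sz+\so,\qquad \sx=(1-\rho)\so-\rho\,\sz,\qquad \sv=\gamma^{-1}(p\,\sz\so-q\,\so\sz),\qquad \sm=\sv-\chi\se.
\end{equation}
As functions, $\se$ is the constant one and $\sx=\bar\eta_1$. Also $\se U\equiv U\equiv U\se$ for every word $U$. For words $U,V,W$, possibly empty, define
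\begin{equation}\label{eq:d}
\sd_{U,V,W}=U\,\sx\,V\,\sm\,W-U\,\sm\,V\,\sx\,W.
\end{equation}

Let $\Pb_{U,V,W}$ be the law of the process $\xi(t)$ started with $U{*}V{*}W$ written from site $1$ onwards, and with $\nu$ on the other sites. We write $\nu(U)$ for the Bernoulli probability of the word $U$.

\begin{prop}\label{prop:six}
Let $f$ depend on $R$ consecutive sites. There is a bounded function $\delta_f$ on configurations with two stars, vanishing when $Y-X\ge R$, such that for all words $U,V,W$,
\begin{equation}\label{eq:six}
C_{f,\sd_{U,V,W}}(t)=\chi^2\,\nu(UVW)\;\E_{U,V,W}\big[\delta_f(\xi(t));\,T>t\big].
\end{equation}
For $f=w$ one can take $\delta_w=-\gamma^{-1}\Id_{[Y=X+1]}$.
\end{prop}

\begin{proof}
Put $\sa_1=\so/\rho$, $\sa_0=\sz/(1-\rho)$ and $\sa_*=\sv/\chi$. Then
\[
\sx=\chi(\sa_1-\sa_0),\qquad \sm=\chi\big(\sa_*-\rho\,\sa_1-(1-\rho)\sa_0\big).
\]
Let $\mathcal C=\{(1,*),(*,0),(0,1)\}$. Expanding~\eqref{eq:d} gives the six-term difference
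\begin{equation}\label{eq:cyclic}
\sd_{U,V,W}=\chi^2\sum_{(\alpha,\beta)\in\mathcal C}\big(U\sa_\alpha V\sa_\beta W-U\sa_\beta V\sa_\alpha W\big).
\end{equation}

For $\xi$ with two stars and $\alpha\ne\beta$, let $\xi^{\alpha\beta}$ be obtained by replacing the left star by $\alpha$ and the right star by $\beta$. It has at most one star. Let $\zeta^{\alpha\beta}(t)$ be the process started from $\xi(0)^{\alpha\beta}$.

Multiplying $\nu$ by $\sa_0$ or $\sa_1$ fixes the letter at one site. Multiplying it by $\sa_*$ puts the signed pair of Lemma~\ref{lem:pair} on two sites. Therefore
\begin{equation}\label{eq:insert}
\begin{aligned}
\int(P_t\tau_xf)\;(U\sa_\alpha V\sa_\beta W)\,d\nu
&=\nu(UVW)\,\E_{U,V,W}\big[\Lambda P_t\tau_xf(\xi(0)^{\alpha\beta})\big]\\
&=\nu(UVW)\,\E_{U,V,W}\big[\Lambda\tau_xf(\zeta^{\alpha\beta}(t))\big],
\end{aligned}
\end{equation}
where the second equality is Lemma~\ref{lem:pair}.

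Sorting two letters commutes with non-decreasing maps of the alphabet. On a bond carrying at most one star, the replacement $\xi\mapsto\xi^{\alpha\beta}$ is such a map. Hence $\zeta^{\alpha\beta}(t)=\xi(t)^{\alpha\beta}$ for $t<T$. At time $T$ the two letters $\alpha$ and $\beta$ are sorted, so $\zeta^{\alpha\beta}(t)=\zeta^{\beta\alpha}(t)$ for $t\ge T$.

Since $\sd_{U,V,W}$ has mean zero, \eqref{eq:cyclic} and~\eqref{eq:insert} now give~\eqref{eq:six} with
\begin{equation}\label{eq:delta}
\delta_f(\xi)=\sum_{(\alpha,\beta)\in\mathcal C}\;\sum_{x\in\Z}\Big(\Lambda\tau_xf(\xi^{\alpha\beta})-\Lambda\tau_xf(\xi^{\beta\alpha})\Big).
\end{equation}
Indeed, after the pair is inserted, the configurations being compared agree outside $[X,Y+1]$. So the inner sum has at most $Y-X+R+1$ non-zero terms, and it may be exchanged with the expectation.

Suppose that $Y-X\ge R$. After the insertion, each of $\alpha$ and $\beta$ occupies a block of one or two sites, and no window of $R$ consecutive sites meets both blocks. The windows that meet neither block have the same total contribution for $\xi^{\alpha\beta}$ and $\xi^{\beta\alpha}$. For $\xi^{\alpha\beta}$, the windows meeting the left block contribute an amount $A(\alpha)$ which does not depend on $\beta$. Those meeting the right block contribute an amount $B(\beta)$ which does not depend on $\alpha$. Thus
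\[
\delta_f(\xi)=\sum_{(\alpha,\beta)\in\mathcal C}\big(A(\alpha)+B(\beta)-A(\beta)-B(\alpha)\big)=0,
\]
because $\mathcal C$ is a cycle. For $Y-X<R$, \eqref{eq:delta} has a bounded number of terms. So $\delta_f$ is bounded.

Finally take $f=w$, so that $R=2$, and let $Y=X+1$. The same cancellation removes all windows except the one joining the two blocks. That window contributes $(r_\alpha-\rho)(l_\beta-\rho)$, where $l$ and $r$ are the mean occupations of the left and right ends of a block:
\[
l_0=r_0=0,\qquad l_1=r_1=1,\qquad l_*=-q/\gamma,\qquad r_*=p/\gamma.
\]
The terms containing $\rho$ cancel around the cycle. What remains is $r_1l_*-r_*l_1=-1/\gamma$.
\end{proof}

\subsection{Decomposition of local functions}

We now show that the functions~\eqref{eq:d} span everything that has mean zero at all densities.

\begin{lem}\label{lem:words}
For $n\ge1$, let $\mathcal R_n\subset\mathcal W_n$ be spanned by the elements of length $n$ of the forms
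\[
\se U,\qquad U\se,\qquad U\sx V\sv W-U\sv V\sx W.
\]
Then $\mathcal W_n=\mathcal R_n+\R\,\sx^n$.
\end{lem}

\begin{proof}
The words in the letters $\se,\sx$ form another basis of $\mathcal W_n$. Let $\pi$ be the multiplicative linear functional with $\pi(\se)=0$ and $\pi(\sx)=1$. It vanishes on $\mathcal R_n$. Since $\so=\rho\,\se+\sx$ and $\sz=(1-\rho)\se-\sx$, we have $\pi(\sv)=-1$.

It suffices to prove that every linear functional $\psi$ on $\mathcal W_n$ that vanishes on $\mathcal R_n$ is a multiple of $\pi$. We use induction on $n$. The case $n=1$ is clear.

Let $n\ge2$. Define a functional $\theta$ on the $\se,\sx$ basis of $\mathcal W_{n-1}$ by
\begin{equation}\label{eq:theta}
\theta(\se^{n-1})=0,\qquad \theta(U\sx W)=\psi(U\sv W).
\end{equation}
The right-hand side does not depend on which occurrence of $\sx$ is replaced, because $\psi(U\sx V\sv W)=\psi(U\sv V\sx W)$. So $\theta$ is well defined. By linearity, the second equation in~\eqref{eq:theta} holds for all homogeneous $U,W$ of total length $n-2$.

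The functional $\theta$ vanishes on basis words that begin or end with $\se$, since $\psi$ does. Moreover
\[
\theta(U\sx V\sv W)=\psi(U\sv V\sv W)=\theta(U\sv V\sx W).
\]
So $\theta$ vanishes on $\mathcal R_{n-1}$. By induction $\theta=b\pi$ for some $b\in\R$.

Put $\phi=\psi+b\pi$. It vanishes on $\mathcal R_n$, and $\phi(U\sv W)=b\pi(U)\pi(W)-b\pi(U)\pi(W)=0$. With $z=q/p<1$, the latter says that
\[
\phi(U\,\sz\so\,W)=z\,\phi(U\,\so\sz\,W).
\]
Hence $\phi$ is determined by the numbers $\phi_k=\phi(\so^k\sz^{n-k})$. For $0\le k\le n-1$, evaluate $\phi$ on $\se\,\so^k\sz^{n-1-k}$ and on $\so^k\sz^{n-1-k}\se$. With the convention $z^0=1$, this gives
\[
\phi_{k+1}+z^k\phi_k=0,\qquad \phi_k+z^{n-1-k}\phi_{k+1}=0.
\]
Since $z^{n-1}\ne1$, all $\phi_k$ vanish. Thus $\psi=-b\pi$.
\end{proof}

\begin{prop}\label{prop:span}
If $h$ is local and $\tilde h$ vanishes identically, then $h$ is equivalent under $\equiv$ to a finite linear combination of functions $\sd_{U,V,W}$.
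\end{prop}

\begin{proof}
After a translation, $h\in\mathcal W_n$ for some $n$. The generators $\se U$ and $U\se$ of $\mathcal R_n$ are equivalent to $U\in\mathcal W_{n-1}$. A generator of the third kind differs from $\sd_{U,V,W}$ by an element of $\mathcal W_{n-1}$. Applying Lemma~\ref{lem:words} in the degrees $n,n-1,\dots,1$, we obtain
\[
h\equiv\sd+\sum_{k=0}^nb_k\sx^k,
\]
where $\sd$ is a linear combination of the $\sd_{U,V,W}$.

Integration against $\nu_\varrho$ is multiplicative on words, so it annihilates $\sd$. Hence $\sum_kb_k(\varrho-\rho)^k=\tilde h(\varrho)=0$ for all $\varrho$. So all $b_k$ vanish.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:finite}}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
We first compute $L^*g_r$ up to translations. Affine terms can be dropped, so we may replace $g_r$ by $\sum_{s\le r}\eta_0\eta_s$. The sum of the translates of this function counts the pairs of particles at distance at most $r$. When a particle moves from site $1$ to site $0$, this count changes by $\eta_{-r}-\eta_{r+1}$. Under $L^*$ that move has rate $p$, and the opposite move has rate $q$. Translating the contribution of every bond to the bond $(0,1)$, we get
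\[
L^*g_r\equiv\big(p(1-\eta_0)\eta_1-q\eta_0(1-\eta_1)\big)(\bar\eta_{-r}-\bar\eta_{r+1})
\equiv\gamma\big(\sx\,\se^{r-1}\sv-\sv\,\se^{r-1}\sx\big).
\]
Since $\sx\,\se^r\equiv\se^r\sx$, we may replace $\sv$ by $\sm$. Thus $L^*g_r\equiv\gamma\sum_{|V|=r-1}\sd_{\emptyset,V,\emptyset}$.

Up to a translation, $\sum_{|V|=r-1}\nu(V)\,\Pb_{\emptyset,V,\emptyset}$ is the law defining $T_r$. So~\eqref{eq:derivative} and~\eqref{eq:six} give
\begin{equation}\label{eq:Cprime}
C'_{f,g_r}(t)=\gamma\chi^2\,\E\big[\delta_f(\xi(t));\,T_r>t\big].
\end{equation}
For $f=w$ the right-hand side is
\[
-\chi^2\,\Pb(T_r>t,\ Y_t=X_t+1)=\chi^2\frac{d}{dt}\Pb(T_r>t).
\]
As $C_{w,g_r}(0)=\chi^2$, this proves (i).

Next suppose that $T_r>t$ and $Y_t-X_t<R$. A sequence of at most $R^2$ rings inside $[X_t,Y_t]$, each choosing the increasing order, sorts the letters of that interval. The stars are then neighbors, and one more ring makes them collide. The probability that the bonds meeting the interval see exactly these rings during $(t,t+1]$ is bounded below in terms of $p$ and $R$. By the Markov property,
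\begin{equation}\label{eq:close}
\Pb(T_r>t,\ Y_t-X_t<R)\le K\,\Pb(t<T_r\le t+1),
\end{equation}
with $K$ independent of $r$. Together with~\eqref{eq:Cprime} this proves (ii).

For (iii), Proposition~\ref{prop:span} allows us to assume $h=\sd_{U,V,W}$. Let $r=|V|+1$. Up to a translation, $\Pb_{U,V,W}$ is the law defining $T_r$, conditioned on an event of probability $\nu(UVW)$. So~\eqref{eq:bound} follows from~\eqref{eq:six} and~\eqref{eq:close}. The last claim is the case $h=L^*g$, which has mean zero under every $\nu_\varrho$.
\end{proof}

\section{Asymptotic analysis: proof of Theorem~\ref{thm:asymptotic}}\label{sec:asymptotic}

We begin with the Green--Kubo integrand.

\begin{lem}\label{lem:ww}
As $t\to\infty$, $C_{w,w}(t)\sim\frac{16}9\,\mathsf M\chi^2/\ell_t$.
\end{lem}

\begin{proof}
By Theorem~\ref{thm:known}(c) and the moment bound in (a) with $m=5/2$, we have $\Var Q_t\sim\mathsf M\ell_t^2$. By (b) and~\eqref{eq:identity}, the first two derivatives of $\Var Q_t-t$ are positive and monotone.

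The monotone density theorem~\cite[Theorem~1.7.2]{BGT87} states that if $u$ is monotone and $\int_0^tu\sim bt^a$, then $u(t)\sim abt^{a-1}$ (here $a,b>0$). Applying it twice gives
\[
2\gamma^2\chi^{-1}C_{w,w}(t)\sim\tfrac49\,\mathsf M\,\ell_t^2/t^2.
\]
We conclude using $\ell_t^3=8\chi\gamma^2t^2$.
\end{proof}

Call a local function $f$ \emph{flat} if $\tilde f'=\tilde f''=0$. Every local $f$ can be written as
\begin{equation}\label{eq:split}
f=\tilde f'\,\bar\eta_0+\tfrac12\tilde f''\,w+f^\circ,\qquad f^\circ\text{ flat}.
\end{equation}
We first show that flat functions are negligible after a short average in time. Put
\begin{equation}\label{eq:V}
\mathcal V_t(f)=\lim_{n\to\infty}\frac1n\Var\Big(\int_0^t\sum_{x=1}^n\tau_xf(\eta(s))\,ds\Big)=2\int_0^t(t-s)\,C_{f,f}(s)\,ds.
\end{equation}
Then $\mathcal V_t^{1/2}$ is a seminorm which respects $\equiv$, and $\mathcal V_t(f)\le t^2C_{f,f}(0)$. For $0<\e<1/2$ define
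\[
\bar C^{\,\e}_{f,g}(t)=\frac1{(\e t)^2}\int_0^{\e t}\!\!\int_0^{\e t}C_{f,g}(t+s-s')\,ds\,ds'.
\]
This is an average of the values of $C_{f,g}$ on $[(1-\e)t,(1+\e)t]$. The double integral is the covariance, per unit length, of the integral of $\sum_x\tau_xf$ over $[t,t+\e t]$ with the integral of $\sum_x\tau_xg$ over $[0,\e t]$. By the Cauchy--Schwarz inequality and stationarity,
\begin{equation}\label{eq:CS}
|\bar C^{\,\e}_{f,g}(t)|\le(\e t)^{-2}\,\mathcal V_{\e t}(f)^{1/2}\,\mathcal V_{\e t}(g)^{1/2}.
\end{equation}

\begin{lem}\label{lem:average}
Suppose that one of $f,g$ is flat and that the other is flat or equal to $w$. Then $\bar C^{\,\e}_{f,g}(t)=o(t^{-2/3})$ for each fixed $\e$.
\end{lem}

\begin{proof}
Lemma~\ref{lem:ww} gives $\mathcal V_t(w)=O(t^{4/3})$. For flat functions, Lemma~\ref{lem:flat} gives $\mathcal V_t=O(t\log t)$. So the right-hand side of~\eqref{eq:CS} is $O(t^{-5/6}\sqrt{\log t})$.
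\end{proof}

\begin{lem}\label{lem:Tr}
For each fixed $r$, $\Pb(T_r>t)\sim\frac{16}9\,\mathsf M\,r/\ell_t$ as $t\to\infty$.
\end{lem}

\begin{proof}
The function $g_r-rw$ is flat, so $\bar C^{\,\e}_{w,g_r}(t)=r\,\bar C^{\,\e}_{w,w}(t)+o(t^{-2/3})$. By~\eqref{eq:identity}, both $C_{w,g_r}$ and $C_{w,w}$ are non-increasing. Hence
\begin{align*}
C_{w,g_r}((1+\e)t)&\le r\,C_{w,w}((1-\e)t)+o(t^{-2/3}),\\
C_{w,g_r}((1-\e)t)&\ge r\,C_{w,w}((1+\e)t)+o(t^{-2/3}).
\end{align*}
Apply Lemma~\ref{lem:ww}, let $\e\to0$, and use~\eqref{eq:identity} once more.
\end{proof}

A general correlation need not be monotone. Theorem~\ref{thm:finite}(iii) serves as the substitute.

\begin{proof}[Proof of Theorem~\ref{thm:asymptotic}]
For $0\le a<b\le\infty$ we have $\int_a^b\Pb(s<T_r\le s+1)\,ds\le\Pb(a<T_r\le b+1)$. So for all local $f,g$, Theorem~\ref{thm:finite}(iii) gives
\begin{equation}\label{eq:variation}
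\int_a^b|C'_{f,g}(s)|\,ds\le K\sum_{1\le r\le K}\Pb(a<T_r\le b+1).
\end{equation}
With $a=t$ and $b=\infty$, this is $O(t^{-2/3})$ by Lemma~\ref{lem:Tr}. With $a=(1-\e)t$ and $b=(1+\e)t$, the same lemma gives
\[
\limsup_{t\to\infty}t^{2/3}\,\big|C_{f,g}(t)-\bar C^{\,\e}_{f,g}(t)\big|\le K\big((1-\e)^{-2/3}-(1+\e)^{-2/3}\big),
\]
where $K$ does not depend on $\e$. Letting $\e\to0$, we find that $C_{f,g}(t)=o(t^{-2/3})$ for every pair covered by Lemma~\ref{lem:average}.

For general $f$ and $g$, equations~\eqref{eq:split} and~\eqref{eq:conservation} give
\[
C_{f,g}=\chi\tilde f'\tilde g'+\tfrac14\tilde f''\tilde g''\,C_{w,w}+\tfrac12\tilde f''\,C_{w,g^\circ}+\tfrac12\tilde g''\,C_{f^\circ,w}+C_{f^\circ,g^\circ}.
\]
The last three terms are $o(t^{-2/3})$, and Lemma~\ref{lem:ww} yields~\eqref{eq:main}. For the current, use $\tilde\jmath'=c$ and $\tilde\jmath''=-2\gamma$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:noise}]
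Write $F(t)=C_{f,f}(t)-\chi(\tilde f')^2$. By Theorem~\ref{thm:asymptotic}, $t^{2/3}F(t)$ is bounded and converges to $b=\frac29\mathsf M\chi^{5/3}\gamma^{-2/3}(\tilde f'')^2$.

Fix $B>1$ and let $\omega<1$. Integration by parts and the bound on $\int_t^\infty|F'|$ show that $\int_{B/\omega}^\infty\cos(\omega t)F(t)\,dt$ converges, with modulus at most $KB^{-2/3}\omega^{-1/3}$. The same integration by parts gives convergence for every $\omega>0$. By dominated convergence,
\[
\omega^{1/3}\int_0^{B/\omega}\cos(\omega t)F(t)\,dt\longrightarrow b\int_0^Bs^{-2/3}\cos s\,ds\qquad\text{as }\omega\downarrow0.
\]
Now let $B\to\infty$ and use $\int_0^\infty s^{-2/3}\cos s\,ds=\frac{\sqrt3}2\Gamma(\frac13)$.
\end{proof}

\section{The crossover: proof of Theorem~\ref{thm:crossover}}\label{sec:crossover}

For integers $a<b$ and $t>0$ define
\begin{equation}
k_t(a,b)=-\sigma_t^{-3}\,\E\big[J_0(t)\,\bar\eta_a(0)\,\bar\eta_b(0)\big].
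\end{equation}
Note that $\sigma_t^3=\gamma\chi^2t$ and $\sigma_t^2=\chi\ell_t/2$.

\begin{lem}\label{lem:k}
The numbers $k_t(a,b)$ form a probability distribution on pairs $a<b$, and
\begin{equation}\label{eq:k}
\sum_{0<b-a\le r}k_t(a,b)=t^{-1}\,\E[T_r\wedge t].
\end{equation}
\end{lem}

\begin{proof}
Start two stars at $a$ and $b$, with $\nu$ elsewhere. For $\alpha,\beta\in\{0,1\}$ let $J^{\alpha\beta}$ be the current $J_0(t)$ in the process $\zeta^{\alpha\beta}$ obtained by replacing the stars by $\alpha$ and $\beta$ at time zero. Then
\[
\E[J_0(t)\bar\eta_a(0)\bar\eta_b(0)]=\chi^2\,\E\big[J^{11}+J^{00}-J^{10}-J^{01}\big].
\]
Compared with $\zeta^{00}$, the process $\zeta^{11}$ has extra particles at $X_t$ and $Y_t$. On $\{T>t\}$, the extra particle of $\zeta^{10}$ is at $X_t$ and that of $\zeta^{01}$ is at $Y_t$. So the bracket vanishes there.

On $\{T\le t\}$, these two processes have their extra particle at the same site. This site is $Y_t$ if the last ring between the two stars chose the increasing order, and $X_t$ otherwise. Such choices do not affect the process with two stars. Given that process and $T$, the bracket therefore has mean
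\[
(1-2q)\Id_{[X_t>0]}+(1-2p)\Id_{[Y_t>0]}=-\gamma\,\Id_{[X_t\le0<Y_t]}.
\]
This shows that $k_t\ge0$.

Next, $J_0(t)-\int_0^tj(\eta(s))\,ds$ is a martingale. By translation invariance, the left-hand side of~\eqref{eq:k} equals $-\sigma_t^{-3}\int_0^tC_{j,g_r}(s)\,ds$. Since $C_{j,g_r}=-\gamma C_{w,g_r}$, equation~\eqref{eq:identity} gives~\eqref{eq:k}. As $r\to\infty$ we have $T_r\to\infty$ in probability, so the total mass is one.
\end{proof}

Sample $(a,b)$ from $k_t$ and set
\[
Z_1^t=-(b+ct)/\ell_t,\qquad Z_2^t=-(a+ct)/\ell_t,\qquad D_t=Z_2^t-Z_1^t.
\]

\begin{lem}\label{lem:tight}
The family $(Z_1^t,Z_2^t)_{t\ge1}$ is tight.
\end{lem}

\begin{proof}
For $M\ge1$ let $I_M=\{a\in\Z:|a+ct|\le M\ell_t\}$. Fix $a\in I_{2M}\setminus I_M$ and put $S=\sum_{b\in I_{2M}\setminus\{a\}}\bar\eta_b(0)$. Let $Q^a_t$ be the position of a single star started at $a$. Changing $\eta_a(0)$ from $0$ to $1$ changes $J_0(t)$ by $\Id_{[Q_t^a>0]}-\Id_{[a>0]}$. Since $\E S=0$, the second indicator may be replaced by any constant, so
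\[
\E[J_0(t)\bar\eta_a(0)S]=\chi\,\E\big[(\Id_{[Q_t^a>0]}-\Id_{[a+ct>0]})\,S\big].
\]
The difference of indicators vanishes unless $|Q_t^a-a-ct|\ge M\ell_t$. By Theorem~\ref{thm:known}(a), this event has probability at most $KM^{-2}$. Also $\|S\|_8\le K(M\ell_t)^{1/2}$. By H\"older's inequality, the expectation is at most $KM^{-7/4}(M\ell_t)^{1/2}$ in modulus.

Now sum over the at most $KM\ell_t$ values of $a$, and use $k_t\ge0$. The pairs that lie in $I_{2M}^2$ but not in $I_M^2$ have total mass at most $KM^{-1/4}\ell_t^{3/2}\sigma_t^{-3}\le KM^{-1/4}$. This is summable over dyadic $M$.
\end{proof}

\begin{prop}\label{prop:D}
We have $\kappa\ge0$. As $t\to\infty$, $D_t$ converges in distribution to a random variable $D\ge0$ with $\E(u-D)_+=\Psi(u)$ for all $u>0$.
\end{prop}

\begin{proof}
Fix $x<y$ and put $m=-\lfloor ct+y\ell_t\rfloor$ and $n=-\lfloor ct+x\ell_t\rfloor$. Let
\[
H_i=\bar N(0,t)-\bar N(i,0),\qquad S=H_n-H_m=\sum_{m<a\le n}\bar\eta_a(0).
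\]
Since $\bar\eta_a^2=(1-2\rho)\bar\eta_a+\chi$, we have
\[
\sum_{m<a<b\le n}\bar\eta_a(0)\bar\eta_b(0)=\tfrac12\big(S^2-(1-2\rho)S-\chi(n-m)\big).
\]
The left-hand side is orthogonal to all affine functions of $\eta(0)$. The centered variable $\frac12(H_m+H_n)$ differs from $J_0(t)$ by such a function. Hence
\begin{equation}\label{eq:box}
\sum_{m<a<b\le n}k_t(a,b)=-\frac1{4\sigma_t^3}\,\E\big[(H_m+H_n)\big(S^2-(1-2\rho)S\big)\big].
\end{equation}

Reversing time and reflecting space preserves the law of the stationary process. The height function of the transformed process is $(i,s)\mapsto N(0,t)-N(-i,t-s)$. So $(H_n,H_m)$ has the law of $(\bar N(-n,t),\bar N(-m,t))$. By Theorem~\ref{thm:known}(d), $-(H_n,H_m)/\sigma_t$ converges in distribution to $(\A(x),\A(y))$.

By Theorem~\ref{thm:known}(a), $H_m/\sigma_t$ and $H_n/\sigma_t$ are bounded in $L^2$. The variable $S/\sigma_t$ has bounded moments of all orders. Thus $(H_m+H_n)S^2/\sigma_t^3$ is uniformly integrable, and the term linear in $S$ contributes $O(1/\sigma_t)$. It follows that~\eqref{eq:box} converges to $\kappa(x,y)$, which is therefore non-negative.

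Let $(Z_1,Z_2)$ be any subsequential limit provided by Lemma~\ref{lem:tight}. We have shown that $\Pb(x\le Z_1,\,Z_2\le y)=\kappa(x,y)$, unless $x$ is an atom of $Z_1$ or $y$ is an atom of $Z_2$. Set $y=x+u$ and integrate over $x$. This gives $\E(u-(Z_2-Z_1))_+=\Psi(u)$, which determines the law of $Z_2-Z_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:crossover}]
Fix $u>0$ and let $r=\lfloor u\ell_t\rfloor$. For $s>0$ put
\[
\phi_t(s)=t^{-1}\E[T_r\wedge st]=s\,\Pb\big(D_{st}\le r/\ell_{st}\big),
\]
where the equality is~\eqref{eq:k}. The functions $\phi_t$ are concave and $1$-Lipschitz, with $\phi_t'(s)=\Pb(T_r>st)$. By Proposition~\ref{prop:D}, they converge to $s\,\Pb(D\le us^{-2/3})$ for a dense set of $s$. So they converge everywhere to a continuous concave function $\phi$.

In particular $D$ has no atom in $(0,\infty)$. Therefore $\Psi'(u)=\Pb(D\le u)$ is continuous, and $\phi(s)=s\,\Psi'(us^{-2/3})$. Since $\phi$ is concave, $\Psi'$ is differentiable outside a countable set.

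Now suppose that $\Psi''(u)$ exists, so that $\phi$ is differentiable at $s=1$. Convergence of concave functions then implies
\begin{equation}\label{eq:limitT}
\lim_{t\to\infty}\Pb(T_r>t)=\phi'(1)=\Psi'(u)-\tfrac23u\,\Psi''(u)
\end{equation}
and
\begin{equation}\label{eq:noatom}
\lim_{\e\to0}\,\limsup_{t\to\infty}\,\Pb\big((1-\e)t<T_r\le(1+2\e)t\big)=0.
\end{equation}

By~\eqref{eq:split} and~\eqref{eq:conservation}, $C_{f,g_r}=\frac12\tilde f''C_{w,g_r}+C_{f^\circ,g_r}$. The first term has the required limit by~\eqref{eq:identity} and~\eqref{eq:limitT}.

For the second term, note that $\mathcal V_{\e t}(g_r)\le(\e t)^2\chi^2r$. So~\eqref{eq:CS} and Lemma~\ref{lem:flat} give $\bar C^{\,\e}_{f^\circ,g_r}(t)=O(t^{-1/6}\sqrt{\log t})$ for fixed $\e$. By Theorem~\ref{thm:finite}(ii), whose constant does not depend on $r$,
\[
\big|C_{f^\circ,g_r}(t)-\bar C^{\,\e}_{f^\circ,g_r}(t)\big|\le K\,\Pb\big((1-\e)t<T_r\le(1+\e)t+1\big).
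\]
By~\eqref{eq:noatom}, $C_{f^\circ,g_r}(t)\to0$.
\end{proof}

\appendix

\section{On time integrals of flat functions}\label{app}

We use the Kipnis--Varadhan inequality for stationary, not necessarily reversible, Markov processes~\cite[Lemma~2.4]{KLO12}. For a local $F$ of mean zero it gives
\begin{equation}\label{eq:KV}
\E\Big(\int_0^tF(\eta(s))\,ds\Big)^2\le Kt\,\sup_{h\text{ local}}\Big\{2\int Fh\,d\nu-\int h\,(-Lh)\,d\nu\Big\},
\end{equation}
with an absolute constant $K$. Let $h^{x,x+1}$ denote $h$ with the variables $\eta_x$ and $\eta_{x+1}$ exchanged. For ASEP,
\[
\int h\,(-Lh)\,d\nu=\tfrac14\sum_x\|h-h^{x,x+1}\|_2^2.
\]

\begin{lem}\label{lem:flat}
If $f$ is flat, then $\mathcal V_t(f)\le Kt\log t$ for $t\ge2$.
\end{lem}

\begin{proof}
Let $\varphi$ be local and $F=\sum_{x=1}^n\tau_x(\varphi-\varphi^{0,1})$. Then $\int Fh\,d\nu=\sum_{x=1}^n\int\tau_x\varphi\,(h-h^{x,x+1})\,d\nu$. So the supremum in~\eqref{eq:KV} is at most $4n\|\varphi\|_2^2$, and
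\begin{equation}\label{eq:swap}
\mathcal V_t(\varphi-\varphi^{0,1})\le Kt\,\|\varphi\|_2^2
\end{equation}
with $K$ independent of $\varphi$.

Expand $f$ in the orthogonal monomials $\bar\eta_A=\prod_{x\in A}\bar\eta_x$. The coefficients of degree one add up to $\tilde f'=0$, so that part is equivalent to zero. The coefficients of degree two add up to $\tilde f''/2=0$. So that part is equivalent to a combination of the functions $\bar\eta_{-s}\bar\eta_0-\bar\eta_{-s}\bar\eta_1$ with $s\ge1$, to which~\eqref{eq:swap} applies. It remains to treat $\bar\eta_A$ with $|A|\ge3$.

For $i,k\ge0$ let $f_{i,k}$ be the monomial obtained by moving the leftmost point of $A$ by $i$ steps to the left, and the rightmost point by $k$ steps to the right. Since $|A|\ge3$, the first and the last gap determine $(i,k)$. So no two of these monomials are translates of each other.

Let $n=\lceil t\rceil$. Run $n$ steps of P\'olya's urn from $(0,0)$: from $(i,k)$ go to $(i+1,k)$ with probability $(i+1)/(i+k+2)$, and otherwise to $(i,k+1)$. After $m$ steps the position is uniform on $\{i+k=m\}$. Let $\theta_e$ be the probability of using the edge $e=(e^-,e^+)$. For the edges leaving level $m$, these probabilities add up to one and each is at most $1/(m+1)$. Hence $\sum_e\theta_e^2\le1+\log n$.

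Put $\hat f=\frac1{n+1}\sum_{i+k=n}f_{i,k}$. Telescoping along the path of the urn and averaging, we get
\[
\bar\eta_A-\hat f=\sum_e\theta_e\,(f_{e^-}-f_{e^+})\equiv\varphi-\varphi^{0,1},\qquad \varphi=\sum_e\theta_e\varphi_e.
\]
Here $\varphi_e$ is the translate of $f_{e^-}$ for which the moving point crosses the bond $(0,1)$. The $\varphi_e$ are distinct monomials, so $\|\varphi\|_2^2\le1+\log n$. Finally
\[
\mathcal V_t(\hat f)\le t^2\,C_{\hat f,\hat f}(0)\le\frac{t^2}{n+1}\le t.
\]
Together with~\eqref{eq:swap} this proves the lemma.
\end{proof}

\end{document}
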